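\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[french,english]{babel}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\JJ}{\mathsf{J}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lto}{\longrightarrow}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\title{Holomorphic maps and subvarieties of Shimura varieties.}
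\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a hyperbolic analogue of the Siu-Yeung theorem, according to which holomorphic curves in abelian varieties meet all ample divisors. It applies to transcendental maps, to targets of any codimension, which may move, and to all Shimura varieties.
\end{abstract}

\selectlanguage{french}
\begin{abstract}
Nous \'etablissons pour toutes les vari\'et\'es de Shimura un th\'eor\`eme d'intersection de type Siu-Yeung, en codimension quelconque et avec cibles mobiles.
\end{abstract}
\selectlanguage{english}
\tableofcontents

\section{Introduction.}

The Bloch-Ochiai theorem describes the subvarieties of an abelian variety that can contain a holomorphic curve. Its companion, conjectured by Lang and proved in \cite{SY}, is about the subvarieties that such a curve has to meet.

\begin{teo}[Siu-Yeung]
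Let $A$ be an abelian variety. The image of a non-constant holomorphic map $\CC\lto A$ meets every ample divisor.
\end{teo}

Ullmo and Yafaev \cite{UY} proved a Bloch-Ochiai theorem for compact Shimura varieties, and Giacomini \cite{Gi} removed the compactness assumption. The purpose of this paper is to prove the companion statement, in every dimension and codimension.

Let $(G,X)$ be a connected Shimura datum with $G$ adjoint, and let $G_1,\dots,G_r$ be the $\QQ$-simple factors of $G$. We realise $X$ as a bounded symmetric domain in $\CC^n\subset X^\vee$, where $X^\vee$ is the compact dual. Let $\Gamma$ be a product of neat arithmetic subgroups of the $G_j(\QQ)^+$; other levels reduce to this one by finite coverings. We write $\pi\colon X\lto S=\Gamma\backslash X$ for the uniformisation. For $J\subset\{1,\dots,r\}$, a subscript $J$ denotes the corresponding partial product, or the projection to it. We call $S$ \emph{simple} if $r=1$.

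Let $B$ be a connected complex manifold of dimension $k\geq1$. Let $f\colon B\lto\CC^n$ be a holomorphic map which is an immersion at some point and whose image meets $X$. We say that $f$ \emph{crosses the boundary} if $f^{-1}(\ol X)$ is compact, or if $k=1$ and $f(B)\not\subset X$. Examples are the non-constant entire curves of \cite{UY}, and the resolutions of irreducible closed analytic subsets of a neighbourhood of $\ol X$.

To let the target move, we fix a holomorphic map $\varphi$ from $B$ to an irreducible projective variety $T$. The pair $(f,\varphi)$ is \emph{free} if there is a component $B^+$ of $f^{-1}(X)$ such that $f(B^+)$ is Hodge generic and $(\varphi,\pi_Jf_J)(B^+)$ is Zariski dense in $T\times S_J$ for all $J\neq\{1,\dots,r\}$. This holds as soon as $(\varphi,\pi f)(B^+)$ is Zariski dense in $T\times S$. An irreducible subvariety $V\subset T\times S$ is \emph{non-degenerate} if its image in $S$ is Hodge generic and each projection $V\lto T\times S_J$ is dominant or generically finite onto its image.

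\begin{teo}\label{main}
Suppose that $f$ crosses the boundary and that $(f,\varphi)$ is free. Let $V\subset T\times S$ be a non-degenerate subvariety of codimension at most $k$. Then the points of $V$ of the form $(\varphi(b),\pi f(b))$, with $b\in f^{-1}(X)$, are Zariski dense in $V$.
\end{teo}

Neither $f$ nor $\varphi$ is assumed algebraic, $S$ need not be compact, and no Hecke translate is taken. When $S$ is simple and $T$ is a point, the statement reads as follows.

\begin{cor}\label{simple}
Let $S$ be simple and let $Y$ be an irreducible closed analytic subset, of dimension $k\ge1$, of a neighbourhood of $\ol X$. If $Y\cap X$ contains a Hodge generic point, then $\pi(Y\cap X)$ meets every irreducible Hodge generic subvariety of codimension at most $k$ in a Zariski dense set.
\end{cor}

For instance, in the Siegel domain of genus $g\geq2$, every such $Y$ of codimension at most $3g-3$ contains the period points of a Zariski dense set of smooth curves.

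For algebraic $f$, the theorem bears on the existential closedness problem, which asks for a converse to the Ax-Schanuel theorem. Let $V\subset\CC^n\times S$ be irreducible, and let $Y$ be the Zariski closure of its first projection. Eterovi\'c and Zhao call $V$ \emph{broad} if $\dim V_J\geq\dim S_J$ for all $J$. They call it \emph{free} if $\pi(Y\cap X)$ is Zariski dense and the second projection of $V$ lies in no proper weakly special subvariety. They conjecture (\cite{EZ}, Conjecture 1.3) that a broad and free $V$ meets the graph of $\pi$ in a Zariski dense set.

\begin{cor}\label{ec}
This conjecture holds whenever $V$ is non-degenerate in $Y\times S$. In particular it holds for all simple $S$.
\end{cor}

Indeed, take for $B$ a resolution of $Y$, for $T$ the closure of $Y$ in $\PP^n$, and $\varphi=f$. The pair $(f,\varphi)$ is free by the Ax-Schanuel theorem recalled in section \ref{prelim}.

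Non-degeneracy cannot be replaced by broadness. Let $S$ be the square of the $j$-line, uniformised by the bidisc, and let $V$ be given by $z_2=z_1/2$ and $w_2=z_1+c$. It is broad and free. As $z_2$ stays in a compact subset of the disc, $V$ misses the graph when $|c|$ is large. We do not determine which degenerate varieties meet the graph.

The two cases treated in \cite{EZ} are $Y=\CC^n$, and $V=Y\times W$ with $Y\cap X$ totally geodesic. For the $j$-function see \cite{EH} and \cite{As}. We borrow from \cite{EH} and \cite{EZ} the idea of solving a limit equation at a boundary point and perturbing the solution. Rescaling at the boundary was applied to the Ax-Lindemann problem by Mok and by Chan and Mok \cite{CM}. Ratner's theorem was applied to totally geodesic $Y$ in \cite{UY2}. Labourie and Mozes \cite{LM} determined the topological closure of $\pi f(f^{-1}(X))$ in compact ball quotients by comparing horocycles with unipotent orbits; lemma \ref{julia} extends that comparison to all ranks. In higher rank the orbit closures can be proper real subvarieties of $S$, so that an intersection with $V$ cannot be obtained from a density statement.

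The proof is organised as follows. In section \ref{prelim} we show that suitable limits of $\Gamma$-translates of $f(B)$ are algebraic, and we use the Ax-Schanuel theorem to reduce theorem \ref{main} to two statements about orbits of $\QQ$-subgroups. The first, proved in section \ref{resc} by descending a chain of boundary components, produces in the limit an orbit foliated by symmetric subdomains of dimension at least $k$. The second, proved in section \ref{stat}, says that such an orbit meets the target. If it did not, then Stokes' formula would show that a complexified family of its leaves misses the target too, and this family would lead to an orbit with larger leaves.

\section{Preliminaries.}\label{prelim}

For a $\QQ$-subgroup $H\subset G$ we put $H^+=H(\RR)^+$ and $\fh={\rm Lie}\,H^+$. We call $H$ \emph{admissible} if it is connected and has no non-trivial $\QQ$-character. Then $\Gamma\cap H^+$ is a lattice in $H^+$, and $H$ is the stabiliser of a rational vector $v_H$ in a representation of $G$.

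Let $v$ be a rational vector in a representation of $G$, not fixed by $G$. The points of $X^\vee$ at which $v$ lies in $F^0$ form a Zariski closed set $X_v^\vee$. A subset of $X$ is \emph{Hodge generic} if it is contained in no $X^\vee_v$.

For $x\in X$, let $\fg=\fk_x\oplus\fp_x$ be the Cartan decomposition. We identify $\fp_x$ with $T_xX$. Its complex structure is $\JJ={\rm ad}\,z_x$, with $z_x$ central in $\fk_x$. Put
$$
\fm_H(x)=\{\xi\in\fp_x:\ \xi\in\fh,\ \JJ\xi\in\fh\}.
$$
This is a complex Lie triple system. It generates a connected semisimple subgroup $M_H(x)\subset H^+$, and $X_H(x)=M_H(x)\,x$ is a totally geodesic complex submanifold of $X$ with tangent space $\fm_H(x)$.

\begin{lem}\label{levi}
Let $H$ be admissible and let $\nu_H(x)=\|v_H\|_x^2$ be the square of the Hodge norm. The function $\nu_H$ is $H^+$-invariant, real rational and plurisubharmonic. The kernel of its Levi form at $x$ is $\fm_H(x)$. In particular, $\fm_H(x)$ contains the tangent space at $x$ of any complex submanifold of $H^+x$ through $x$.
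\end{lem}
\begin{proof}
The Hodge decomposition depends rationally on $x$ and $\ol x$. An element $\xi\in\fp_x$ acts by a self-adjoint operator, so the second derivative of $\nu_H(\exp(t\xi)x)$ at $t=0$ is $4\|\xi v_H\|_x^2$. As $X$ is K\"ahler, the Levi form is a positive multiple of $\|\xi v_H\|_x^2+\|(\JJ\xi)v_H\|_x^2$.
\end{proof}

We keep the hypotheses of theorem \ref{main} and suppose, for a contradiction, that the points in its statement lie in a proper closed subvariety $V_0\subset V$. Choose a countable algebraically closed subfield of $\CC$ over which $T$, the $S_j$, $V$, $V_0$ and all special subvarieties are defined. The word \emph{generic}, used alone, means generic over this field. Let $\cK$ be the closure in $X\times B$ of
$$
\{(\gamma f(e),e):\ \gamma\in\Gamma,\ e\in f^{-1}(X)\}.
$$
Groups act on $X\times B$ through the first factor. Theorem \ref{main} will be deduced from the next two results.

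\begin{teo}\label{orbit}
There exist $b\in B$, $x\in X$ and an admissible group $H$ with the following properties.
\begin{enumerate}
\item The map $f$ is an immersion at $b$, the point $f(b)$ lies in a boundary component $F$ of $X$, and $b$ is isolated in $f^{-1}(F)$.
\item The orbit $H^+x$ is Hodge generic, $H^+x\times\{b\}\subset\cK$, and $\dim_\CC\fm_H(x)\geq k$.
\item Let $J$ be the set of $j$ such that $H$ has trivial image in $G_j$. Then $(\varphi(b),\pi_J(x_J))$ is generic in $T\times S_J$.
\end{enumerate}
\end{teo}

\begin{teo}\label{meet}
Let $H$ be an admissible group with non-trivial image in every $G_j$, and let $H^+x$ be a Hodge generic orbit with $\fm_H(x)\neq0$. Let $W\subset S$ be a smooth locally closed subvariety. If some $G^+$-translate of $X_H(x)$ meets $\pi^{-1}(W)$ transversally at some point, then $H^+x$ meets $\pi^{-1}(W)$.
\end{teo}

The Ax-Schanuel theorem (\cite{MPT}, Theorem 1.1) is the following statement. If $A\subset X^\vee\times S$ is algebraic and $U$ is a component of its intersection with the graph of $\pi$, then $\dim U\leq\dim A-n$, unless the image of $U$ in $S$ lies in a proper weakly special subvariety. We need it in families, and argue as in \cite{BU}.

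\begin{lem}\label{isolated}
Let $W\subset S$ be a smooth locally closed subvariety of codimension $k$ such that all projections $W\lto S_J$ have maximal rank everywhere. For every $d$ there is a Zariski closed subset $W_0\subset W$, containing no Hodge generic point, with the following property. If $L\subset X^\vee$ is algebraic, of pure dimension $k$ and of degree at most $d$, then $L\cap\pi^{-1}(W\setminus W_0)$ is discrete.
\end{lem}
\begin{proof}
Suppose that $U$ is a positive dimensional component of $L\cap\pi^{-1}(W)$ containing a Hodge generic point. The smallest weakly special subvariety containing $\pi(U)$ is then of the form $S_I\times\{p_J\}$, with $I$ the complement of $J$. The map $W\lto S_J$ is not an immersion, so it is a submersion, and its fibres have dimension $\dim S_I-k$. The Ax-Schanuel theorem for $S_I$ gives $\dim U\leq0$. So there is no such $U$.

The principal bundle $P=\Gamma\backslash(X\times G(\CC))$, its flat connection and the map $P\lto X^\vee$, $(x,g)\mapsto g^{-1}x$, are algebraic (\cite{Mi}, Chapter III). Consider the pairs $(L,q)$, with $L$ in the Chow variety and $q\in P|_W$, such that the leaf through $q$ meets the preimage of $L\times W$ in positive dimension at $q$. The condition says that for each $l$, the equations of $L\times W$ generate an ideal of colength at least $l$ in the ring of $l$-jets of the leaf. It is therefore Zariski closed. The image in $W$ of the set of these pairs is constructible, and we have seen that it is covered by the countably many proper special subvarieties. Hence it is covered by finitely many of them. We take for $W_0$ its closure.
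\end{proof}

The next lemma makes lemma \ref{isolated} applicable although $f$ is transcendental. We use two theorems of Bishop (see \cite{Ch}). A limit of analytic sets of pure dimension $k$ and locally bounded volume is analytic of pure dimension $k$. A closed pure dimensional analytic subset of finite volume in a Zariski open subset of $X^\vee$ has algebraic closure. The volume bounds will come from Crofton's formula and uniform finiteness in the o-minimal structure $\RR_{an}$ (see \cite{VDD}). \emph{Definable} always refers to this structure.

\begin{lem}\label{algebraic}
Let $b$ satisfy (1) of theorem \ref{orbit}, and let $Y$ be the image under $f$ of a small neighbourhood of $b$. There is a constant $d$ with the following property. For each $(x,b)\in\cK$, there are a ball $U$ centred at $x$, elements $\gamma_i\in\Gamma$, and an algebraic set $L\ni x$ of pure dimension $k$ and degree at most $d$, such that $\gamma_iY\cap U$ converges to $L\cap U$, and $Y\cap\gamma_i^{-1}U$ converges to $\{f(b)\}$.
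\end{lem}
\begin{proof}
We take for $Y$ a definable closed submanifold of a ball $D$, with $Y\cap F=\{f(b)\}$. The volumes of the sets $gY\subset X^\vee$, for $g\in G(\CC)$, are bounded by a constant $d$.

Choose $\gamma_i\in\Gamma$ and $b_i\to b$ with $\gamma_if(b_i)\to x$. Write a Cartan decomposition $\gamma_i^{-1}=\kappa_ia_i\kappa_i'$. In the affine chart $\cO\supset X$ which realises $X$ as a Siegel domain of the second kind, the split torus acts diagonally, and the Weyl chamber can be chosen so that the eigenvalues of $a_i$ lie in $(0,1]$. After extraction, $\kappa_i\to\kappa$, $\kappa_i'\to\kappa'$, and $a_i$ tends to a linear map $a$. Hence $\gamma_i^{-1}$ converges to $\beta=\kappa a\kappa'$, locally uniformly on the Zariski open set $\cO'=\kappa'^{-1}\cO\supset X$.

After a further extraction, $\gamma_iY$ converges in $\beta^{-1}(D)$ to an analytic set $Y_\infty\ni x$, of pure dimension $k$ and volume at most $d$. We have $\beta(Y_\infty)\subset Y$. The holomorphic map $\beta$ sends $X$ to $\ol X$ and $x$ to $f(b)\in F$, so $\beta(X)\subset F$. It follows that $\beta$ is constant, equal to $f(b)$, on $Y_\infty\cap X$. The components of $Y_\infty$ through $x$ therefore lie in $\beta^{-1}(f(b))$, and so they are closed in $\cO'$. We take for $L$ the closure of their union.
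\end{proof}

We now derive theorem \ref{main} from theorems \ref{orbit} and \ref{meet}. Let $b,x,H,J$ be as in theorem \ref{orbit}, let $I$ be the complement of $J$, and put $t=\varphi(b)$. As $k\leq\dim\fm_H(x)\leq\dim S_I$, we have $\dim V\geq\dim(T\times S_J)$. By non-degeneracy, $V$ dominates $T\times S_J$. There is thus a generic point $(t,p)$ of $V$ with $p_J=\pi_J(x_J)$. The point $p$ is Hodge generic, and all projections of the fibre $V_t$ to partial products have maximal rank at $p$.

Cutting $V_t$ by general hypersurfaces through $p$ and shrinking, we obtain a variety $W\ni p$ as in lemma \ref{isolated}. We may assume that $\{t\}\times W$ misses $V_0$ and lies in the smooth locus of $V\lto T$. With $d$ given by lemma \ref{algebraic}, we replace $W$ by $W\setminus W_0$, which still contains $p$.

We claim that $H^+x$ misses $\pi^{-1}(W)$. Otherwise, apply lemma \ref{algebraic} at a common point $x'$. Near $(t,\pi(x'))$ there is a holomorphic map $\Phi$ to $\CC^k$ whose zero set lies in $V\setminus V_0$ and has fibre $W$ over $t$. On $\gamma_iY\cap U$ put
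$$
\Phi_i(y)=\Phi\big(\varphi(f^{-1}(\gamma_i^{-1}y)),\pi(y)\big),
$$
where $f^{-1}$ is the local inverse at $b$. Then $\Phi_i-\Phi(t,\pi(\cdot))$ tends to $0$ uniformly. By lemma \ref{isolated}, $x'$ is an isolated zero of $\Phi(t,\pi(\cdot))$ on $L$. So after shrinking $U$, there is $c>0$ such that for large $i$ we have $|\Phi_i|>c$ near $\partial U$, and $|\Phi_i|<c$ at some point. Over the ball of radius $c$, the map $\Phi_i$ is proper, hence finite, hence surjective. A zero of $\Phi_i$ gives a point $(\varphi(e),\pi f(e))$ of $V\setminus V_0$, which is excluded. This proves the claim.

Let $W'\subset S_I$ be the fibre of $W$ over $p_J$. It is smooth, of codimension $k$. Let $L\subset X_H(x)$ be a linear section of dimension $k$ in Harish-Chandra coordinates centred at $x$, and choose $g\in G_I^+$ with $\pi(gx)=p$. As $p$ is Hodge generic, lemma \ref{isolated} shows that $gx$ is isolated in the intersection of $gL$ with the preimage of $W'$. The dimensions are complementary in $X_I$, so the intersection persists when $g$ is perturbed. By Sard's theorem it is transversal for almost all perturbations. Theorem \ref{meet}, applied in $S_I$, now shows that $\pi(H^+x)$ meets $W'\times\{p_J\}$. This contradicts the claim.

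\section{Rescaling at the boundary.}\label{resc}

This section is devoted to the proof of theorem \ref{orbit}.

Let $D$ be a bounded symmetric domain, and let $G_D$ be the group of real points of the associated simply connected group. Let $F'$ be a proper boundary component of $D$. We recall the realisation of $D$ as a Siegel domain of the third kind, with a component opposite to $F'$ at infinity (\cite{WK}; \cite{AMRT}, III.4). There is an affine chart of $D^\vee$, with coordinates $(\tau,u,s)$, in which
$$
D=\{s\in F',\ \im\tau-h_s(u,u)\in C\},\qquad F'=\{(0,0,s):s\in F'\}.
$$
Here $C$ is an open convex cone, containing no line, in an abelian subalgebra of ${\rm Lie}\,G_D$, and $h_s(u,u)\in\ol C$. For each $A\in C$ there is a homomorphism $\rho_A\colon{\rm SL}_2(\RR)\lto G_D$. It sends $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ to the translation of $\tau$ by $tA$, and ${\rm diag}(t,t^{-1})$ to
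$$
a_t\colon(\tau,u,s)\mapsto(t^2\tau,tu,s).
$$
It is non-trivial exactly on the irreducible factors of $D$ on which $F'$ is proper. The slice $s\mapsto(iA,0,s)$ is an equivariant totally geodesic embedding of $F'$ in $D$. It is orthogonal to $\ker ds$ for every invariant metric.

\begin{lem}\label{julia}
Let $c\colon(\CC,0)\lto D^\vee$ be a holomorphic germ with $c(0)\in F'$ and $c(z)\in D$ for $\im z>0$. Then $A=(\tau\circ c)'(0)$ lies in $C$. Put $N=d\rho_A\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. For $\im\zeta$ large, the limit
$$
c_\infty(\zeta)=\lim_{\eps\to0^+}\exp(-N/\eps)\,c(\eps+\eps^2\zeta)
$$
exists in $D$, and $c_\infty$ is a holomorphic immersion.
\end{lem}
\begin{proof}
Write $c=(\tau,u,s)$. Let $\lambda\neq0$ be a linear form which is non-negative on $C$. The function $\lambda\tau$ vanishes at $0$ and has positive imaginary part for $\im z>0$. Its derivative at $0$ is therefore real and positive. This gives $A\in C$. By Taylor's formula,
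$$
a_\eps^{-1}\exp(-\eps A)\,c(\eps+\eps^2\zeta)\lto\big(\zeta A+\tfrac12\tau''(0),\,u'(0),\,s(0)\big),
$$
and this point is in $D$ when $\im\zeta$ is large. We conclude with the identity
$\exp(-N/\eps)=\rho_A\left(\begin{smallmatrix}\eps&1\\-1&0\end{smallmatrix}\right)a_\eps^{-1}\exp(-\eps A)$.
\end{proof}

We use Ratner's theorem in the following form (\cite{Ra}; see \cite{Sh} for the rationality of the group). Let $N\in\fg$ be nilpotent, and let $M$ be the smallest $\QQ$-subgroup whose real Lie algebra contains $N$. Then the set of accumulation points of $\Gamma\exp(tN)$ in $\Gamma\backslash G^+$, as $t\to+\infty$, is $\Gamma M^+$.

\begin{lem}\label{ratner}
Let $H$ be admissible, and let $N$ be an analytic map from a connected real analytic manifold $\Sigma$ to the nilpotent elements of $\fg$. Let $H'$ be the smallest $\QQ$-subgroup containing $H$ and all the $\exp(tN(y))$. Then $H'$ is admissible. For $y$ in a residual subset of $\Sigma$, every point of $H'^+$ is a limit of elements $\gamma h\exp(N(y)/\eps)$, with $\gamma\in\Gamma$, $h\in H^+$ and $\eps\to0^+$.
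\end{lem}
\begin{proof}
Let $M$ be the smallest $\QQ$-subgroup whose Lie algebra contains ${\rm Ad}(h)N(y)$ for all $(h,y)\in H^+\times\Sigma$. It is admissible. It is normalised by $H(\QQ)\cap H^+$, hence by $H$, and $H'=MH$. There are only countably many $\QQ$-subgroups. So for a residual set of $y$, and then a dense set of $h$, the group $M$ is the one attached to the single element ${\rm Ad}(h)N(y)$. For these, $\Gamma h\exp(N(y)/\eps)$ accumulates on all of $\Gamma M^+h$.
\end{proof}

\subsection{The inductive construction.}

Let $F$ be $X$ or one of its boundary components. It is a bounded symmetric domain in its affine span $\langle F\rangle\subset\CC^n$, and a product of domains $F_j\subset\ol X_j$. Put $J(F)=\{j:F_j=X_j\}$. A \emph{stage} consists of such an $F$ together with the following data:
\begin{itemize}
\item an irreducible component $Z$ of $f^{-1}(\langle F\rangle)$, and a connected component $E$ of $Z_{\rm reg}\cap f^{-1}(F)$;
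\item a product $\iota\colon F\lto X$ of equivariant totally geodesic holomorphic embeddings $F_j\lto X_j$, equal to the identity for $j\in J(F)$;
\item an admissible group $H$, whose image in $G_j$ is trivial exactly for $j\in J(F)$.
\end{itemize}
The map $\iota$ extends to the compact duals, and we put $\wt f=\iota\circ f\colon Z\lto X^\vee$. We let $G_F$ act on $X$ through $\iota$. The \emph{dimension} of the stage is $m=\dim Z$. We require four conditions.
\begin{itemize}
\item[(a)] $(h\wt f(e),e)\in\cK$ for all $h\in H^+$ and $e\in E$.
\item[(b)] The set $H^+\wt f(E)$ is Hodge generic.
\item[(c)] At each point $e$ where $f|_E$ is an immersion, $\fm_H(\wt f(e))$ contains a complex subspace of dimension $k-m$ orthogonal to $d\wt f(T_eE)$.
\item[(d)] At some point of $E$, the map $f\colon B\lto\CC^n$ is an immersion, and the value of $(\varphi,\pi_Jf_J)$ is generic for every $J\subset J(F)$ other than $\{1,\dots,r\}$.
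\end{itemize}
Freeness says that $F=X$, $E=B^+$, $H=1$ is a stage of dimension $k$. In a stage of dimension $0$, with $Z=\{b\}$, we have $F\neq X$, and $b$, $\wt f(b)$ and $H$ satisfy theorem \ref{orbit}. So it remains to prove the following.

\begin{prop}\label{step}
If there is a stage of dimension $m>0$, there is one of smaller dimension.
\end{prop}

We assume that $f^{-1}(\ol X)$ is compact, and indicate at the end the changes needed in the other case.

\subsection{Construction of the new group.}

The set $Z$ is not compact, since $f$ is not constant on it. Hence the open definable set $E$ is not dense in the connected manifold $Z_{\rm reg}$. Its frontier therefore contains a connected real analytic hypersurface $\Sigma$, with $E$ on at least one side, and $f(\Sigma)\subset\partial F$. We shall shrink $\Sigma$ several times. A proper complex analytic subset meets $\Sigma$ in a nowhere dense set. So we may assume that $f$ is an embedding near $\Sigma$, and that $\Sigma$ meets no other component of $f^{-1}(\langle F\rangle)$. We may also assume that $f(\Sigma)$ lies in one $G_F$-orbit, and that the map sending $y\in\Sigma$ to the boundary component of $f(y)$ has constant rank.

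Take an analytic vector field on $\Sigma$, transverse to the complex tangent spaces. Let $c_y(z)$ be its complexified flow, with the sign chosen so that $c_y(z)\in E$ for small $z$ with $\im z>0$. Apply lemma \ref{julia} to $f\circ c_y$ in $F$. We get a nilpotent $N(y)$ and a number $\theta(y)>0$ such that, with $y_\eps=c_y(\eps+i\theta(y)\eps^2)$, the limit
\begin{equation}\label{limit}
x(y)=\lim_{\eps\to0^+}\exp(-N(y)/\eps)\,\wt f(y_\eps)
\end{equation}
exists in $X$. We choose $N$ and $\theta$ definable, hence analytic after shrinking. Note that $y_\eps=c_{c_y(\eps)}(i\theta(y)\eps^2)$, and that $(y,\eps)\mapsto(c_y(\eps),\eps\sqrt{\theta(y)})$ is a local diffeomorphism along $\eps=0$. So the points $y_\eps$ fill a one-sided neighbourhood of $\Sigma$.

Let $\cE\subset X^\vee\times B$ be the compact set $\{(\wt f(e),e):e\in\ol E\}$. By o-minimality, $\exp(-N(y)/\eps)\cE$ has a Hausdorff limit $\cE(y)$ as $\eps\to0^+$. A definable family which converges pointwise does so uniformly on some open set. We may thus assume that this limit and the limit (\ref{limit}) are uniform on $\Sigma$. Both are then continuous in $y$. By Bishop's theorem, $\cE(y)\cap(X\times B)$ is analytic.

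Let $H'$ be the group given by lemma \ref{ratner}. By that lemma and (a), we have
\begin{equation}\label{inK}
H'^+\big(\cE(y)\cap(X\times B)\big)\subset\cK
\end{equation}
for a residual set of $y$.

The orbit $H'^+x(y)$ is also Hodge generic for a residual set of $y$. If not, Baire's theorem gives a vector $v$ and an open set of $y$ for which $x(y)$ lies in the Zariski closed set $Q=\bigcap_{h\in H'^+}hX_v^\vee$. The point $\exp(N(y)/\eps)x(y)$ belongs to $Q$. Its invariant distance to $\wt f(y_\eps)$ tends to $0$, hence so does its Euclidean distance. Therefore $\wt f(y)\in Q$ for these $y$. By analytic continuation $\wt f(Z)\subset Q$, contrary to (b).

Finally, near $\Sigma$ the function $\nu_{H'}\circ\wt f$ is a quotient of two real analytic functions on $Z$. By (\ref{limit}) it is bounded on one side of $\Sigma$. After shrinking once more, \emph{it extends analytically across $\Sigma$}.

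We fix a point $y_0\in\Sigma$ in the two residual sets above. Let $F'$ be the boundary component containing $f(y_0)$. The set $J(F')$ does not depend on $y_0$, and the image of $H'$ in $G_j$ is trivial exactly for $j\in J(F')$. The map $(\varphi,\pi_{J(F')}f_{J(F')})$ is holomorphic on a connected neighbourhood of $E\cup\Sigma$ in $Z_{\rm reg}$. By (d), we may also require that its value at $y_0$ be generic.

\subsection{End of proof of proposition \ref{step}.}

We use the coordinates $(\tau,u,s)$ attached to $F'\subset\ol F$, and identify $Z$ near $y_0$ with its image under $f$. By the constant rank assumption, $\Sigma'=\Sigma\cap F'$ is a manifold with tangent spaces $T\Sigma\cap TF'$.

Let $e\in\Sigma'$, and let $\lambda\neq0$ be a linear form which is non-negative on $C$. The function $\im\lambda\tau$ is non-negative on $\Sigma$ and vanishes at $e$. Its differential on $T_eZ$ is non-zero, by lemma \ref{julia} applied to $c_e$. So the kernel of this differential is $T_e\Sigma$. This has two consequences.

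First, $T_eZ\cap T_eF'\subset T_e\Sigma$. Hence $\Sigma'$ is a complex manifold, of some dimension $m'<m$, with tangent spaces $TZ\cap TF'$. It therefore coincides near $y_0$ with $f^{-1}(\langle F'\rangle)$. We let $Z'$ be the component of $f^{-1}(\langle F'\rangle)$ through $y_0$, and $E'$ the component of $Z'_{\rm reg}\cap f^{-1}(F')$ through $y_0$.

Second, fix one $\lambda$ and put $z=\lambda\tau$. On $T_eZ$ we have $d\tau=A(e)\,dz$, with $A(e)\in C$. The function $A(e)$ is real and holomorphic, so it equals a constant $A$ near $y_0$.

Choose a holomorphic map $p(w,e)\in Z$, defined near $(0,y_0)$ in $\CC\times\Sigma'$, with $p(0,e)=e$ and $z(p(w,e))=w$. For small $t>0$ the point $e_t=p(it^2,e)$ lies in $E$, on the chosen side of $\Sigma$. As $t\to0$,
$$
a_t^{-1}e_t\lto(iA,0,s(e)),
$$
uniformly for $e\in\Sigma'$ near $y_0$. Write $(y_0)_t$ in the form $y_\eps$, where $(y,\eps)\to(y_0,0)$ as $t\to0$, and put $h_t=\exp(-N(y)/\eps)\in H'^+$. Then $h_t\wt f((y_0)_t)\to x(y_0)$ and $h_t\cE\to\cE(y_0)$. Since $G^+$ acts properly on $X$, the elements $h_ta_t$ remain bounded. From now on $t$ runs through a sequence along which $h_ta_t\to g$. Define
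$$
\iota'(s)=g\,\iota(iA,0,s),\qquad \wt f'=\iota'\circ f.
$$
The element $g$ is trivial on the factors in $J(F')$, so $\iota'$ has the required form. For $e\in\Sigma'$ near $y_0$ we have, uniformly,
\begin{equation}\label{newmap}
h_t\wt f(e_t)\lto\wt f'(e).
\end{equation}

We check that $F',Z',E',\iota',H'$ form a stage. By (\ref{newmap}), the analytic set $\cE(y_0)\cap(X\times B)$ contains $(\wt f'(e),e)$ for $e$ near $y_0$, hence for all $e\in E'$. So (a) follows from (\ref{inK}). Condition (b) holds because $\wt f'(y_0)=x(y_0)$, and (d) holds at $y_0$.

For (c), let $e\in\Sigma'$ be near $y_0$ and put $x'=\wt f'(e)$. Transport by $h_t$ the space $d\wt f(T_{e_t}E)$, and the orthogonal subspace given by (c) at $e_t$. After extraction they converge to orthogonal subspaces $P$ and $P_1$ of $T_{x'}X$, of dimensions $m$ and $k-m$. We have $P_1\subset\fm_{H'}(x')$, because $H\subset H'$ and $h_t\in H'^+$. By (\ref{newmap}), $P$ contains $d\wt f'(T_eE')$.

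Use $g\iota$ to write a vector $\xi\in P$ in coordinates $(\xi_\tau,\xi_u,\xi_s)$. It is the limit of $da_t^{-1}(\xi_t)$ for some $\xi_t\in T_{e_t}E$. Then $\xi_t$ tends to $(0,0,\xi_s)$, which consequently lies in $T_eZ\cap T_eF'$. So $P_2=P\cap\ker ds$ has dimension at least $m-m'$. If $\xi\in P_2$, then $\xi_t\to0$. Since $\nu_{H'}\circ\wt f$ is smooth across $\Sigma$, its Levi form on $\xi_t$ tends to $0$. By invariance under $h_t$, the Levi form of $\nu_{H'}$ vanishes on $\xi$. Lemma \ref{levi} gives $P_2\subset\fm_{H'}(x')$. Moreover $P_2$ is orthogonal to the slice $\iota'(F')$.

Thus $P_1\oplus P_2$ is a subspace of $\fm_{H'}(x')$, of dimension at least $k-m'$, orthogonal to $d\wt f'(T_eE')$. This proves (c) near $y_0$. Now (c) is an upper bound for the rank of the Levi form of $\nu_{H'}$ on the normal space. It is therefore a closed real analytic condition, and it extends to the connected set on which $f|_{E'}$ is an immersion.

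There remains the case where $k=1$ and we only know that $f(B)\not\subset X$. Then $B^+$ has a frontier point. This point is not isolated in the frontier, by the convexity of $X$ and the maximum principle. So the frontier contains an analytic arc $\Sigma$. We argue as above, with $E$ replaced by a half-disc along $\Sigma$. Here $m'=0$, so the analyticity of $\cE(y_0)$ is not needed. This completes the proof of proposition \ref{step} and of theorem \ref{orbit}.

\section{A stationary family and application of Stokes' formula.}\label{stat}

It remains to prove theorem \ref{meet}. We first find a direction in which the leaves can be moved.

\begin{lem}\label{direction}
Let $H\neq G$ be admissible, with non-trivial image in every $G_j$, and let $H^+x$ be Hodge generic. There is $\xi\in\fh\setminus\fk_x$ which commutes with $M_H(x)$.
\end{lem}
\begin{proof}
Let $\fz$ be the centraliser of $M_H(x)$ in $\fg$, and suppose that $\fh\cap\fz\subset\fk_x$. The tangent space $P$ of $H^+x$ at $x$ is the projection of $\fh$ to $\fp_x$. The $M_H(x)$-equivariant projection $\fg\lto\fz$ preserves $\fh$, $\fk_x$ and $\fp_x$. Hence $P\cap\fz=0$.

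Let $(\xi_i)$ be a basis of $\fm_H(x)$ and put $\eta=\sum[\xi_i,\JJ\xi_i]\in\fh\cap\fk_x$. On $\fp_x$ we have ${\rm ad}\,\eta=\JJ R$, with $R$ symmetric and commuting with $\JJ$. By the formula for the bisectional curvature, the quadratic form of $R$ at $\xi$ is a fixed non-zero multiple of $\sum(\|[\xi_i,\xi]\|^2+\|[\JJ\xi_i,\xi]\|^2)$. So $R$ is semi-definite, with kernel $\fp_x\cap\fz$. The space $P$ is stable under the semisimple operator ${\rm ad}\,\eta$ and meets its kernel trivially. It therefore lies in the image of $R$. On this image $\JJ$ is a polynomial in ${\rm ad}\,\eta$, because $R$ is definite there. Hence $P$ is stable under $\JJ$.

So $H^+x$ is a complex manifold. Lemma \ref{levi} gives $P=\fm_H(x)$, whence $\fh=\fm_H(x)\oplus(\fh\cap\fk_x)$. This algebra is normalised by $z_x$. A rational generator of its top exterior power is then a Hodge vector at $x$, and it is fixed by $H$. As $H^+x$ is Hodge generic, this vector is fixed by $G$. So $H$ is normal, and therefore equal to $G$.
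\end{proof}

Let $H$, $x$, $W$ be as in theorem \ref{meet}. Put $M_0=M_H(x)$, $X_0=X_H(x)$ and $e=\dim X_0$. We may cut $W$ by general hypersurfaces through the given transversal point, and then shrink it. So we assume that
$$
W=\{\theta_1=\dots=\theta_e=0,\ \theta_0\neq0\},
$$
where the $\theta_i$ are automorphic forms of the same weight and the $d(\theta_i/\theta_0)$ are independent along $W$. Multiplying them by a cusp form which does not vanish at that point, we arrange that their Petersson norms are at most $1$. Let
$$
\cZ=\{g\in G^+:\ gX_0\text{ meets }\pi^{-1}(W)\text{ transversally at no point}\}.
$$
This is a proper closed subset of $G^+$, stable under left multiplication by $\Gamma$. It suffices to show that $H^+\not\subset\cZ$.

The main step is the following unique continuation property, in the spirit of Rad\'o's theorem.

\begin{prop}\label{rado}
Let $H'$ be admissible and let $g\in G^+$, with $gM_0g^{-1}\subset H'^+$ and $H'^+g\subset\cZ$. Let $\xi\in\fh'$ commute with $gM_0g^{-1}$. Let $D$ be the component containing $\RR$ of $\{t\in\CC:\exp(t\xi)gx\in X\}$. Then for all $h\in H'^+$ and $t\in D$, the submanifold $h\exp(t\xi)gX_0$ of $X$ meets $\pi^{-1}(W)$ transversally at no point.
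\end{prop}

\subsection{Proof of proposition \ref{rado}.}

We may replace $X_0$ by $gX_0$ and take $g=1$. The set $D$ is a horizontal strip. The $t\in D$ for which the conclusion holds form a closed set, stable under real translations and containing $\RR$. We show that it is open. After a translation and a real dilation of $t$, we have an $M_0$-equivariant holomorphic map
$$
j\colon X_0\times\{|t|<6\}\lto X,
$$
and the conclusion is known for real $t$. We shall prove it for $|t|<1/2$.

Let $\omega\geq0$ be the pull-back by $j$ of the Chern form of the automorphic line bundle, and let $\kappa$ be an $M_0$-invariant product K\"ahler form. For $h$ in the probability space $(\Gamma\cap H'^+)\backslash H'^+$, we pull back the $\theta_i$ by $h\circ j$, keeping the same notation. Then $dd^c\log\|\theta_i\|=-\omega$ outside the zeros. Put
$$
\Phi=(\theta_1/\theta_0,\dots,\theta_e/\theta_0),\qquad\Theta=\theta_0^{e+2}\,d'\Phi_1\wedge\dots\wedge d'\Phi_e,
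$$
where $d'$ is the differential along $X_0$. This $\Theta$ is a holomorphic section of an equivariant hermitian line bundle, and it is divisible by $\theta_0$. By Cauchy's inequalities, the $\theta_i$, $\Theta/\theta_0$ and their derivatives are bounded over $|t|\leq5$, uniformly in $h$. We normalise the metric so that $\lambda=\log\|\Theta\|\leq0$.

The transversal intersections form the curve
$$
Z=Z^h=\{\theta_1=\dots=\theta_e=0,\ \Theta\neq0\}.
$$
It is smooth, closed in $\{\Theta\neq0\}$ and \'etale over the $t$-plane. It has no point with $t$ real. We put $Z_R=Z\cap\{\lambda\geq-R\}$. Below, $R$ is large and the constants do not depend on $h$ or $R$.

We average in the manner of Ruelle and Sullivan \cite{RS}. Consider an $M_0$-equivariant measurable family of measures $\mu^h$, with compact support in $t$ and locally finite mean mass. Its average over $h$, pushed forward to $X_0$, is a multiple $\langle\mu\rangle$ of the invariant volume. If $\alpha^h$ is such a family of currents of dimension one, then
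\begin{equation}\label{stokes}
\langle d\alpha\rangle=0.
\end{equation}
Indeed, the average of $\alpha$ pushes forward to an invariant form of odd degree on $X_0$. This form vanishes, because $M_0$ contains the geodesic symmetries.

\begin{lem}\label{area}
Over $|t|\leq3$ we have $\langle[Z_R]\wedge i\,dt\wedge d\ol t\rangle\ll1$ and $\langle[Z_R]\wedge\kappa\rangle\ll R$.
\end{lem}
\begin{proof}
For $c\in\CC^e$, let $v_c$ be the holomorphic vector field on $\{\Theta\neq0\}$, tangent to $X_0$, with $d\Phi(v_c)=c$. Within distance $\exp(-2R)$ of $Z_R$ we have $\lambda\geq-R-1$. There $v_c$ and its first derivatives are at most $|c|\exp(O(R))$. Put $\delta=\exp(-bR)$, with $b$ a large constant. For $|c|\leq\delta$, the time one flow of $v_c$ injects $Z_R$ into $\{\Phi=c\}$. It preserves $t$, stays in the above neighbourhood and is $C^1$-close to the identity.

Let $\psi$ be a regularised maximum of the constant $-(b+2)R$ and of
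$$
\psi_0=\tfrac12\log\big(\|\theta_1\|^2+\dots+\|\theta_e\|^2+\delta^2\|\theta_0\|^2\big).
$$
Then $\psi$ is smooth, $|\psi|\ll R$, and $\omega_\psi=\omega+dd^c\psi\geq0$. On the above neighbourhood $\psi=\psi_0$. There $\omega_\psi^e$ is the average of the currents $[\Phi=c]$ for a Fubini-Study measure which gives mass $2^{-e}$ to the ball $|c|\leq\delta$. Let $\chi(t)\geq0$ be a test function, equal to $1$ for $|t|\leq3$ and supported in $|t|<4$. It is thus enough to bound $\langle\chi\,\omega_\psi^e\wedge\beta\rangle$ for $\beta=i\,dt\wedge d\ol t$ and for $\beta=\kappa$. By (\ref{stokes}),
$$
\langle\chi\,\omega_\psi^e\wedge\beta\rangle=\langle\chi\,\omega^e\wedge\beta\rangle+\sum_{l=0}^{e-1}\langle\psi\,dd^c\chi\wedge\omega_\psi^l\wedge\omega^{e-1-l}\wedge\beta\rangle.
$$
For the first $\beta$ the sum vanishes. For the second, choose a test function $\chi_1(t)$ with $\pm dd^c\chi\leq\chi_1\,i\,dt\wedge d\ol t$. The term of index $l$ is at most a constant times
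$$
R\,\langle\chi_1\,i\,dt\wedge d\ol t\wedge\omega_\psi^l\wedge\omega^{e-1-l}\wedge\kappa\rangle.
$$
The form $\chi_1\,i\,dt\wedge d\ol t$ is closed, so by (\ref{stokes}) the last mean does not depend on $\psi$.
\end{proof}

This growth is slow enough for $Z$ to be parabolic on average, as in Ahlfors' criterion. For a function $w$ on $Z$, we write $|dw|^2$ for the measure $dw\wedge d^cw\wedge[Z]$.

Let $w=\max(\lambda+2R,0)$. Let $\chi(t)$ now be equal to $1$ for $|t|\leq2$ and supported in $|t|<3$. For fixed $R$, the form $dw$ is bounded and supported in $Z_{2R}$. So (\ref{stokes}) applies to $\chi^2w\,d^cw\wedge[Z]$, and gives
$$
\langle\chi^2|dw|^2\rangle\leq\big|\langle\chi^2w\,dd^c\lambda\wedge[Z]\rangle\big|+2\langle\chi^2|dw|^2\rangle^{1/2}\langle w^2|d\chi|^2\rangle^{1/2}.
$$
We have $w\leq2R$, and $dd^c\lambda$ is bounded by a multiple of $\kappa$ on $Z$. By the two estimates of lemma \ref{area}, the first term on the right and $\langle w^2|d\chi|^2\rangle$ are both $O(R^2)$. Hence $\langle\chi^2|dw|^2\rangle\ll R^2$.

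Put $\eta(s)=\min(1,\max(s+2,0))$ and
$$
\eta_l=\frac1l\sum_{i=l}^{2l-1}\eta(2^{-i}\lambda).
$$
The function $\eta_l$ is supported in some $Z_R$, and $\eta_l\to1$ pointwise on $Z$. The differentials of the $l$ summands are carried by disjoint sets. By the last estimate, each summand has bounded mean energy. Therefore $\langle\chi^2|d\eta_l|^2\rangle\ll1/l$.

Define a function $\ell$ on $Z$ by
$$
\ell=\max(0,-\log|t+i/2|)\ \text{ if }\im t>0,\qquad\ell=0\ \text{ if }\im t<0.
$$
\emph{Since $Z$ has no point with $t$ real}, $\ell$ is locally Lipschitz on $Z$, with bounded differential. It is bounded, supported in $|t|\leq1$, and harmonic where it is positive. Apply (\ref{stokes}) to $\eta_l^2\,\ell\,d^c\ell\wedge[Z]$. With the Cauchy-Schwarz inequality this yields
$$
\langle\eta_l^2|d\ell|^2\rangle\leq4\langle\ell^2|d\eta_l|^2\rangle\ll1/l.
$$
By Fatou's lemma, $\langle|d\ell|^2\rangle=0$. As $Z$ is \'etale over the $t$-plane, for almost all $h$ it has no point with $|t|<1/2$ and $\im t>0$. The lower half-disc is treated in the same way. A transversal intersection persists when $h$ is perturbed, so the conclusion holds for all $h$. Proposition \ref{rado} is proved.

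\subsection{End of proof of theorem \ref{meet}.}

Suppose that $H^+\subset\cZ$. Consider the pairs $(H',g)$, with $H'\supset H$ admissible and $g\in G^+$, such that
$$
gM_0g^{-1}\subset H'^+,\qquad H'^+g\subset\cZ,\qquad H'^+gx\text{ is Hodge generic}.
$$
The pair $(H,1)$ is one of them. Choose a pair for which $\dim\fm_{H'}(gx)$ is maximal. Put $x_1=gx$ and $M_1=M_{H'}(x_1)$. This group contains $gM_0g^{-1}$. Since $\cZ\neq G^+$, we have $H'\neq G$. Lemma \ref{direction} provides $\xi\in\fh'$, commuting with $M_1$, such that $c(t)=\exp(t\xi)x_1$ is not constant.

The centraliser of $M_1$ in $\fp_{x_1}$ is a complex Lie triple system. Let $M_2$ be the semisimple group that it generates, and put $X_2=M_2x_1$. The curve $c$ lies in $X_2^\vee$, and $X_2$ is a component of $X\cap X_2^\vee$. So $c$ maps the strip $D$ of proposition \ref{rado} to $X_2$. If $g_2\in M_2$ and $g_2x_1=c(t)$ with $t\in D$, then $g_2gX_0=\exp(t\xi)gX_0$. By the proposition,
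\begin{equation}\label{moved}
H'^+g_2g\subset\cZ.
\end{equation}

By Liouville's theorem, $D\neq\CC$. Changing the sign of $\xi$ if necessary, we find a point $t_0\in\partial D$ with $D$ lying above it. Apply lemma \ref{julia} to $z\mapsto c(t_0+z)$ in $X_2$. We obtain a nilpotent $N\in{\rm Lie}\,M_2$ and an immersion $c_\infty$. Fix a value $x_2=c_\infty(\zeta_0)$. We can write
$$
c(t_0+\eps+\eps^2\zeta_0)=\exp(N/\eps)\,g_\eps x_1,
$$
with $g_\eps\to g'$ in $M_2$ and $g'x_1=x_2$. Let $H''$ be the group attached to $H'$ and $N$ by lemma \ref{ratner}, with $\Sigma$ a point. By that lemma and (\ref{moved}), $H''^+g'g\subset\cZ$. Also $g'$ centralises $gM_0g^{-1}$.

The orbit $H''^+x_2$ is Hodge generic. Otherwise it lies in a set $Q=\bigcap_{h\in H''^+}hX_v^\vee$. Then $c(t_0)=\lim\exp(N/\eps)x_2$ lies in $Q$. Since $Q$ is Zariski closed and stable under $\exp(\RR\xi)$, it contains the whole curve $c$. Hence it contains $H'^+x_1$, which is false. So $(H'',g'g)$ is one of our pairs.

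Both $\xi$ and $N$ lie in $\fh''$. In the Hausdorff space $H''^+\backslash X$, the class of $c_\infty(\zeta)$ is therefore the limit of the classes of $c(t_0+i\eps^2\im\zeta)$. This limit does not depend on $\zeta$. Thus the complex curve $c_\infty$ lies in $H''^+x_2$. By lemma \ref{levi}, its tangent at $x_2$ is a non-zero element of $\fm_{H''}(x_2)\cap{\rm Lie}\,M_2$. As $g'$ centralises $M_1$, the space $\fm_{H''}(x_2)$ also contains $\fm_{H'}(x_1)$, which meets ${\rm Lie}\,M_2$ trivially. Hence
$$
\dim\fm_{H''}(x_2)>\dim\fm_{H'}(x_1),
$$
contrary to maximality. This proves theorem \ref{meet}, and with it theorem \ref{main}.

\end{document}
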